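\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\parskip=\medskipamount

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\af}{{\mathfrak a}}
\newcommand{\qf}{{\mathfrak q}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
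\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Speh}{\operatorname{Speh}}

\begin{document}
\title[Normalizing factors]{\Large\bf On the order and the winding numbers of
global normalizing factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $G$ be a connected reductive group over $\Q$. The continuous spectrum
enters Arthur's trace formula for $G$ through logarithmic derivatives of
intertwining operators. Each such operator is the product of a normalized
operator, which is of local nature, and a scalar normalizing factor, which
carries the global information. This paper is about the scalar factor.

By the usual product formula it is enough to consider a maximal parabolic
subgroup $P=MU$. Let $\pi$ be a representation in the discrete spectrum of
$M(\A)$ which is trivial on $A_M(\R)^0$. We write
$$r(\pi,z)=\prod_v r(\pi_v,z)$$
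for the normalizing factor denoted by $\tilde r_{\ov P|P}(\pi,z)$ in
\cite[\S5]{Mu2}. It is meromorphic on $\C$ and has absolute value one on $i\R$.
Apart from finitely many local factors, it is a quotient of products of
automorphic $L$-functions \cite{L1}.

M\"uller \cite{Mu1}, \cite{Mu2} proved that $r(\pi,z)$ has finite order and that
its winding number along $i\R$ grows at most polynomially. His exponents grow
with $\dim G$, and he expressed the expectation that the true order is $1$
\cite[\S4]{Mu2}. Polynomial bounds were enough for the absolute convergence of
the spectral side \cite{FLM1}. For asymptotic questions, Finis, Lapid and
M\"uller \cite{FLM2} conjectured a much stronger bound, uniform in the level,
which they called the tempered winding number property (TWN). Its logarithmic
form (TWN+) is due to Finis and Lapid \cite{FL1}. These properties are known for
inner forms of $\GL_n$ and $\SL_n$, for $G_2$, and for quasi-split classical
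groups \cite{FLM2}, \cite{FL1}. The proofs use functional equations of the
$L$-functions. For quasi-split classical groups these come from the endoscopic
classification \cite{A3}, \cite{Mk}. The obstacle in general is that the
Langlands--Shahidi method gives functional equations only for generic cusp forms.

We shall show that the functional equations are not needed. The necessary
information can be read off from residual Eisenstein series on a larger group.

To state the result, let $\wt G$ be the simply connected cover of the
$\Q$-simple normal subgroup of $G$ which contains $U$, and let $\wt M$ be the
preimage of $M$. We call $\wt G$ {\it classical} if it is the restriction of
scalars of an absolutely simple group of type $A$, $B$, $C$ or $D$ over a number
field, the types ${}^3D_4$ and ${}^6D_4$ being excluded. The group need not be
quasi-split. Put
$$\wt\qf(\pi)=2+\wt N(\pi)+\|\wt\chi_\pi\|,$$
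where $\wt N(\pi)$ is the level and $\wt\chi_\pi$ the infinitesimal character of
the pull-back of $\pi$ to $\wt M(\A)$ (see \S1.1).

\begin{theo}\label{th0.1}
Suppose that $\wt G$ is classical. There is a constant $C$, depending only on
$G$, such that the following holds for all $\pi$ in the discrete spectrum of
$M(\A)^1$ and all $T\in\R$.

\noindent
1) The number of zeros and poles of $r(\pi,z)$ with $|\Im z-T|\le1$, counted
with multiplicity, is at most $C\log(\wt\qf(\pi)+|T|)$.

\noindent
2) We have
$$\int_T^{T+1}\left|\frac{r'(\pi,it)}{r(\pi,it)}\right|dt
\le C\log(\wt\qf(\pi)+|T|).$$

\noindent
3) The function $r(\pi,z)$ has order at most one. That is, it is a quotient of
two entire functions which are $O(\exp|z|^{1+\epsilon})$ for every $\epsilon>0$.
\end{theo}

The order of magnitude in 1) and 2) cannot be improved, as
$\xi(z)/\xi(z+1)$ shows for $\SL_2$. Levi subgroups of classical groups have
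classical simple factors, so the theorem applies to every rank one factor
occurring in the trace formula of such a group.

\begin{cor}\label{c0.2}
Every connected reductive group over a number field whose simple factors are
classical has the properties (TWN) and (TWN+).
\end{cor}

This includes the orthogonal and spin groups of arbitrary quadratic forms, and
the unitary groups of arbitrary hermitian and skew-hermitian forms over division
algebras. In the quasi-split case it removes the dependence on \cite{A3} and
\cite{Mk}. Results in which (TWN) is a hypothesis become unconditional for these
groups, as far as this hypothesis is concerned. An example is the limit
multiplicity theorem of \cite{FL2} in the form \cite[Corollary 6.4]{GLMS}.

The method also reaches two exceptional cases, again without a genericity
assumption.

\begin{theo}\label{th0.3}
Let $G$ be split simple over a number field, and let $(G,M)$ be of type
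$(E_6,D_5)$ or $(E_7,E_6)$. Then the three assertions of Theorem \ref{th0.1}
hold for every cuspidal $\pi$, with a constant $C$ depending on $\pi$.
\end{theo}

It follows that for every cusp form on these Levi subgroups, the partial
half-spin $L$-function of degree $16$, respectively the partial standard
$L$-function of degree $27$, has $O(T\log T)$ zeros and poles up to height $T$ in
any vertical strip. We do not settle the conjecture for exceptional groups in
general. Our argument needs a group which contains $G$ as a Levi factor, and for
$F_4$ or $E_8$ there is none.

We now describe the proof. Everything reduces to part 1) for cuspidal $\pi$.
Let $f(z)$ be the product of the unramified local factors. The Maass--Selberg
relation bounds $f$ in the right half-plane, and a Jensen type argument counts
its zeros with $\Re z\ge\delta$. This works for every group. It says nothing
about zeros very close to the axis, and these are the whole difficulty. They
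correspond to poles just to the left of the axis.

Write $\pi=\tau\otimes\pi_0$, where $\tau$ lives on a general linear group.
Replace $\tau$ by a Speh representation and $G$ by a correspondingly larger
group. The longest constant term of the resulting Eisenstein series contains the
factor
\begin{equation}\label{0.1}
f(z)\,f(z+b)\cdots f(z+(n-1)b)\prod_{0\le i<j<n}h(2z+(i+j)b).
\end{equation}
Here $b$ is a positive integer and $h$ belongs to a general linear group. No
other constant term contains $f(z)$. The line $\Re z=0$ now lies strictly inside
the positive chamber. So a non-real pole of (\ref{0.1}) near this line would
produce a square integrable automorphic form with a non-real Casimir eigenvalue.
Hence every non-real pole of $f$ near the axis is cancelled by a zero of one of
the other factors. These factors are evaluated well inside the right half-plane,
where we can count zeros. Real poles are controlled by taking $n$ large, which
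makes the residue non-unitary at an unramified place unless $z$ lies in a set of
bounded cardinality.

Several ingredients have a history. Gelbart and Shahidi \cite{GS} and Gelbart
and Lapid \cite{GL} used Eisenstein series and the Maass--Selberg relation to
bound $L$-functions of generic forms. Square integrability of residues was used
to locate poles by M{\oe}glin and Waldspurger \cite{MW1}, and unitarity of
residues by Kim \cite{Ki}. Induction from Speh representations is a tool in
M{\oe}glin's work on classical groups, for example \cite{Mo}. What we add is the
use of such series to count poles on the {\it left} of the unitary axis. The
generalized doubling method \cite{CFGK}, \cite{Ca} gives another access to many
of the $L$-functions of classical groups. We make no use of it.

In \S1 we fix notation and list the known facts that we need. In \S2 we count
zeros away from the axis, and in \S3 we study the residual Eisenstein series.
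Both sections apply to arbitrary groups. Cusp forms on classical groups are
treated in \S4, and the proof of Theorem \ref{th0.1} is completed in \S5.
Theorem \ref{th0.3} is proved in \S6.

\section{Preliminaries}

We use the notation of \cite[\S\S1, 2]{Mu2}, except that unipotent radicals are
denoted by $U$. Groups over number fields are regarded as groups over $\Q$ by
restriction of scalars. Discrete and cuspidal representations of a Levi subgroup
$M$ are always trivial on $A_M(\R)^0$. Implied constants depend on $G$, but not
on $\pi$ or $T$, unless we say otherwise.

\subsection{}
Fix an embedding $G\subset\GL_d$ in which a maximal split torus is diagonal, and
let $K(N)\subset G(\A_f)$ be the principal congruence subgroup of level $N$. Its
component at a prime dividing $N$ has an Iwahori factorization. The level
$N(\pi)$ is the least $N$ such that $\pi$ has a nonzero vector fixed by
$K(N)\cap M(\A_f)$. Let $\chi_\pi$ be the infinitesimal character, and put
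$$\qf=\qf(\pi)=2+N(\pi)+\|\chi_\pi\|,\qquad \ell(T)=\log(\qf+|T|).$$
The number $\wt\qf(\pi)$ is defined in the same way for the pull-back to
$\wt M$. Replacing $\qf$ by a fixed power does not affect any of our statements.
In this sense the choice of the embedding is irrelevant, and so is the
difference between $\|\chi_\pi\|$ and the parameter $\Lambda_\pi$ of \cite{Mu2}
and \cite{FLM2}.

We let $S$ consist of $\infty$ and the primes dividing an integer $N$. Here $N$
is a multiple of $N(\pi)$ and of a fixed sufficiently divisible integer, and
$\log N\ll\log\qf$. When several representations are in play, we use the same
$N$ for all of them. Note that $\sum_{p\in S}\log p\ll\log\qf$.

For a meromorphic function $f$ and an interval $I$, let $n(f;I,T)$ be the number
of zeros and poles of $f$, with multiplicity, such that $\Re z\in I$ and
$|\Im z-T|\le1$.

\subsection{}
Let $P=MU$ be maximal. Let $M(\pi,z)$ be the global intertwining operator
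$M_{\ov P|P}$ on the $\pi$-isotypical space, and let $J(\pi_v,z)$ be the local
one. Put $r^S(\pi,z)=\prod_{v\notin S}r(\pi_v,z)$. On vectors which are spherical
outside $S$ we have
\begin{equation}\label{1.1}
M(\pi,z)=r^S(\pi,z)\bigotimes_{v\in S}J(\pi_v,z).
\end{equation}
The factors of $r^S$ are given by the Gindikin--Karpelevich formula. Since the
Satake parameters of unitary representations are bounded, there is $c_0\ge1$ such
that for $\Re z\ge c_0$ the operator $M(\pi,z)$ is holomorphic and
$|r^S(\pi,z)|\asymp1$. We shall freely rescale $z$ by a positive constant.

For an arbitrary Levi subgroup $M$, a cuspidal representation $\sigma$ of $M(\A)$
and a reduced root $\gamma$ of $A_M$, we write $M_\gamma(\sigma,\lambda)$ and
$r^S_\gamma(\sigma,\lambda)$ for the operator and the partial factor of the
corresponding rank one Levi subgroup. They depend only on
$\lambda(\gamma^\vee)$.

\subsection{}
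We need four local facts. Let $I$ be a bounded interval.

(L1) The number $n(r(\pi_v,\cdot);I,T)$ is $O_I(\log p)$ if $v=p$, and $O_I(1)$ if
$v=\infty$. Indeed, $r(\pi_p,z)$ is a rational function of a power of $p^{-z}$,
whose degree is bounded in terms of the root datum, and $r(\pi_\infty,z)$ is a
product of boundedly many quotients of Gamma functions \cite[\S3]{Mu2}.
Consequently
\begin{equation}\label{1.2}
n(r/r^S;I,T)\ll_I\log\qf.
\end{equation}

(L2) The number of distinct poles of $J(\pi_v,z)$ in $I$ is $O_I(1)$, uniformly
in $v$ and $\pi_v$. This follows by embedding $\pi_v$ into a representation
induced from a supercuspidal one, or into a principal series if $v=\infty$, and
factoring the operator \cite[\S2]{Sh}, \cite[IV.1]{Wa}.

(L3) The operator $J(\pi_v,z)$ does not vanish at any point. For every $z_0$
there is thus a $K_v$-finite vector whose image has a pole or a nonzero value at
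$z_0$. (See \cite{Sh}, or the proof of Lemma \ref{l2.1}.)

(L4) Suppose that $p\notin S$ and that the pull-back of $\pi_p$ to $\wt M(\Q_p)$
has a spherical constituent. Then $r(\pi_p,z)$ is, up to a constant, the
Gindikin--Karpelevich factor of this constituent. This is clear from the
construction in \cite[\S3]{Mu2}, since Plancherel measures are preserved by the
pull-back.

\subsection{}
We also need two global facts.

(G1) For every discrete $\pi$ the function $r(z)=r(\pi,z)$ has finite order and
satisfies
\begin{equation}\label{1.3}
r(z)\,\ov{r(-\ov z)}=1.
\end{equation}
After enlarging $c_0$ we have $|r'(z)/r(z)|\ll1$ for $|\Re z|\ge c_0$. These are
Proposition 4.1, formula (5.2) and Proposition 5.1 of \cite{Mu2}.

(G2) If $\pi$ is cuspidal, then
\begin{equation}\label{1.4}
\|M(\pi,z)\|\ll1+|\Im z|^{-1},\qquad 0<\Re z\le c_0.
\end{equation}
To see this, let $\|\varphi\|=1$, $z=x+it$ and $m=\|M(\pi,z)\varphi\|$. Langlands'
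formula for the norm of a truncated Eisenstein series \cite[\S4]{A1},
\cite[IV.3]{MW2} gives
$$0\le\frac{e^{2ax}-e^{-2ax}m^2}{2x}+\frac m{|t|},$$
where the truncation parameter $a$ depends only on $G$. This implies (\ref{1.4}).

In particular, the poles of $M(\pi,z)$ with $\Re z>0$ are real and simple. We
denote the set of these poles by $\cR(\pi)$. By (\ref{1.1}) and (L2) it is
finite.

\subsection{}
The next lemma allows us to change the center of $G$. Reductions of this kind
also appear in \cite{FL1}.

\begin{lem}\label{l1.1}
1) For every discrete (resp.\ cuspidal) representation $\pi$ of $M(\A)$ there is
a discrete (resp.\ cuspidal) representation $\wt\pi$ of $\wt M(\A)$ such that
$\log\qf(\wt\pi)\ll\log\wt\qf(\pi)$ and $r^S(\pi,z)$ is a constant multiple of
$r^S(\wt\pi,z)$. Here $S$ is chosen for $\wt\pi$.

\noindent
2) Suppose that $\wt G$ is the derived group of $G$. For every cuspidal
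representation $\wt\pi$ of $\wt M(\A)$ there is a cuspidal representation $\pi$
of $M(\A)$, unramified outside $S$, such that $\log\qf(\pi)\ll\log\qf(\wt\pi)$
and $r^S(\pi,z)=r^S(\wt\pi,z)$.
\end{lem}

\begin{proof}
1) Write the simply connected cover of the derived group as $\wt G\times G_2$.
The image of $(\wt M\times G_2)(\A)$ in $M(\A)$ is normal with abelian quotient.
Since $M(\Q)A_M(\R)^0\backslash M(\A)$ has finite volume, there is a compact set
$\Omega$ with
$$M(\A)=M(\Q)A_M(\R)^0\,\wt M(\A)\,G_2(\A)\,\Omega.$$
Choose $\phi\ne0$ in $\pi$ which is fixed by the congruence subgroup of level
$\wt N(\pi)$ in $\wt M$. For some $g\in G_2(\A)\Omega$, the function
$m\mapsto\phi(mg)$ on $\wt M(\A)$ is nonzero and square integrable. It is
cuspidal if $\phi$ is, and its level is $O(\wt N(\pi))$. Let $\wt\pi$ be an
irreducible representation to which it has a nonzero projection. The local
components of $\wt\pi$ are constituents of the pull-backs of those of $\pi$, so
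(L4) applies.

2) Let $\phi\neq0$ in $\wt\pi$ have level $N$, and let $Z$ be the connected
center of $G$. Fix a bump function $\eta$ on $Z(\R)^0/A_G(\R)^0$ with small
support. Put
$$\Phi(\gamma mzk)=\phi(m)\eta(z)$$
for $\gamma\in M(\Q)$, $m\in\wt M(\A)$, $z$ in the preimage of the support of
$\eta$ and $k\in K(N)\cap M(\A_f)$, and put $\Phi=0$ elsewhere. The rational
points of the torus $G/\wt G$ are discrete in its adelic points. Hence $\Phi$ is
well defined if the support of $\eta$ is small enough, independently of $\phi$.

The function $\Phi$ is cuspidal of level $N$. It has the same eigenvalues as
$\phi$ for the spherical Hecke algebras of $\wt M(\Q_p)$, $p\notin S$, and for
the center of the enveloping algebra of $\wt M(\R)$. Its derivatives along
$Z(\R)$ have norm $O(\|\Phi\|)$. Therefore $\Phi$ has a nonzero projection to an
irreducible cuspidal $\pi$ whose infinitesimal character on $Z(\R)$ is bounded.
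This $\pi$ has the required properties.
\end{proof}

\section{Zeros away from the imaginary axis}

In this section $G$ is arbitrary, $P$ is maximal and $\pi$ is cuspidal. Put
$f(z)=r^S(\pi,z)$.

\begin{lem}\label{l2.1}
There is $C>0$ such that
$$|f(z)|\ll\qf^C(2+|z|)^C\bigl(1+|\Im z|^{-1}\bigr),\qquad0\le\Re z\le c_0.$$
The poles of $f$ with $\Re z>0$ are simple and belong to $\cR(\pi)$.
\end{lem}

\begin{proof}
Fix a non-real $z$ with $0<\Re z\le c_0$. For each $v\in S$ we construct vectors
$\phi_v,\phi'_v$ of norm $O(1)$ for which
$\langle J(\pi_v,z)\phi_v,\phi_v'\rangle$ is not too small.

Let $v=p$, and let $K'$ be the $p$-component of $K(N)$, of level $p^e$. Let
$\xi$ be a unit vector of $\pi_p$ fixed by $K'\cap M(\Q_p)$. Let $\phi_p$ and
$\phi_p'$ be the sections supported on $P(\Q_p)K'$ and $\ov P(\Q_p)K'$,
respectively, which equal $\xi$ on $K'$. Their norms are at most $1$. By the
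Iwahori factorization,
$$(J(\pi_p,z)\phi_p)(1)=\vol(K'\cap\ov U(\Q_p))\,\xi.$$
Hence the matrix coefficient is independent of $z$ and is at least $p^{-Ce}$.

Let $v=\infty$, and let $\xi$ be a unit vector in a minimal $K$-type of
$\pi_\infty$. The Casimir eigenvalues of $\pi_\infty$ and of this $K$-type are
$O(\qf^2)$ \cite{Vo}. It follows that $\|\pi_\infty(X)\xi\|\ll\qf\|X\|$ for $X$ in
the Lie algebra of $M(\R)$. Put $\epsilon=\epsilon_0/(\qf+|z|)$ with a small
constant $\epsilon_0$. Choose smooth functions $\psi$ on $\ov U(\R)$ and $\psi'$
on $U(\R)$, with values in $[0,1]$, which are supported in the $\epsilon$-ball
about $1$ and equal to $1$ on the ball of half this radius. Let $\phi_\infty$ be
the section for $(P,z)$ which equals $\psi\xi$ on $\ov U(\R)$. Let
$\phi'_\infty$ be the section for $(\ov P,-\ov z)$ which equals $\psi'\xi$ on
$U(\R)$. Up to a fixed constant, the matrix coefficient is
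$$\int_{U(\R)}\int_{\ov U(\R)}\langle\phi_\infty(\ov uu),\xi\rangle\,\psi'(u)\,
d\ov u\,du.$$
Where the integrand is nonzero we have $\ov uu=y\ov u_1$ with $y\in P(\R)$ and
$\ov u_1\in\ov U(\R)$, and all four elements lie within $O(\epsilon)$ of $1$. If
$\epsilon_0$ is small, the real part of the integrand is therefore at least
$\frac12\psi(\ov u_1)\psi'(u)$. So the integral is $\gg\epsilon^{2\dim U}$ in
absolute value.

Now keep these vectors fixed in the compact picture and let the parameter vary.
The local matrix coefficients are integrals over compact sets, hence entire. By
(\ref{1.4}), the matrix coefficients of $M(\pi,\cdot)$ are holomorphic in the
right half-plane off the real axis, for all vectors of the Hilbert space. Thus
(\ref{1.1}) holds for our vectors at the point $z$, and (\ref{1.4}) gives the
bound. It extends to $\Re z=0$ by continuity. The last assertion follows from
(\ref{1.1}) and (L3).
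\end{proof}

For $x\ge0$ let $k(x)$ be the number of elements of $\cR(\pi)$ greater than $x$.

\begin{prop}\label{p2.2}
For $\delta>0$ and $x\ge0$ we have
$$n(f;[x+\delta,\infty),T)\ll_\delta\ell(T)+k(x).$$
\end{prop}

\begin{proof}
We may assume that $x<c_0$. With $C$ as in Lemma \ref{l2.1}, put
$$g(z)=\frac{f(z)}{\qf^C(z+2)^C}\cdot\frac{z-x}{z+1}
\prod_{y\in\cR(\pi),\,y>x}\frac{z-y}{z+y-2x}.$$
By Lemma \ref{l2.1}, $g$ is holomorphic and bounded for $\Re z\ge x$, and
$|g|\ll1$ on the line $\Re z=x$. The maximum principle gives $|g|\ll1$ in the
whole half-plane.

At $z_1=c_0+1+iT$ we have $|f(z_1)|\gg1$, and each factor of the product has
absolute value at least $(2c_0+1)^{-1}$. Hence
$$-\log|g(z_1)|\le O(\ell(T)+k(x)).$$
Let $\eta$ be a zero of $f$ with $\Re\eta\ge x+\delta$ and $|\Im\eta-T|\le1$. Then
$\Re\eta<c_0$, and the Blaschke factor $(z-\eta)/(z+\ov\eta-2x)$ has absolute
value at most $1-\delta'$ at $z_1$, where $\delta'>0$ depends on $\delta$ and
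$c_0$. Dividing $g$ by all these factors preserves its upper bound. This gives
the estimate for the zeros. The number of poles is at most $k(x)$.
\end{proof}

\section{Poles of residual Eisenstein series}

In this section $G'$ is an arbitrary reductive group and $P=LU$ is a maximal
parabolic subgroup of $G'$. Let $R$ be a standard parabolic subgroup of $L$ with
Levi component $M'$, and let $\sigma$ be a cuspidal representation of $M'(\A)$.
Let $\mu$ be a linear combination of the simple roots of $R$ with positive
coefficients.

We assume that $\rho$ is an irreducible space of square integrable automorphic
forms on $L$ with the following property: the only nonzero cuspidal component of
its elements along standard parabolic subgroups is the constant term along $R$,
and this lies in the space induced from $\sigma$ with exponent $-\mu$. We assume
that $\rho$ and $\sigma$ are unramified outside $S$.

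Let $\varpi$ be a generator of $(\af_L^{G'})^*$ which is positive for $P$, and put
$$\lambda_s=-\mu+s\varpi.$$
Let $\Sigma$ be the set of reduced roots of $A_{M'}$ in $U$. Since $\rho_v$ embeds
into the representation induced from $\sigma_v$ with exponent $-\mu$, we have
\begin{equation}\label{3.1}
r^S(\rho,s)=\prod_{\gamma\in\Sigma}r^S_\gamma(\sigma,\lambda_s).
\end{equation}
The simple roots of $\ov P(R)$ are those of $R$ and one further root, which we
write as $-\gamma_0$ with $\gamma_0\in\Sigma$.

\begin{prop}\label{p3.1}
Suppose that $\Re s_0>0$ and that $\Re\lambda_{s_0}(\gamma^\vee)>0$ for all
$\gamma\in\Sigma\setminus\{\gamma_0\}$. Let $m_1$ be the number of these $\gamma$
for which $M_\gamma(\sigma,\lambda_s)$ has a pole at $s_0$. Let $m$ be the order
of the pole of $r^S(\rho,s)$ at $s_0$.

\noindent
1) We have $m\le m_1+1$.

\noindent
2) If $m>m_1$, then $s_0$ is real. Moreover, there is a nonzero square
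integrable automorphic form on $G'$ with cuspidal support
$(\sigma,\lambda_{s_0})$. At every $v\notin S$ it is spherical and has the Satake
parameter of the representation induced from $(\sigma_v,\lambda_{s_0})$.
\end{prop}

\begin{proof}
We may assume that $m>m_1$. By (\ref{1.1}) and (L3) there is a vector $\varphi$
in the space induced from $\rho$, spherical outside $S$, such that
$M(\rho,s)\varphi$ has a pole of order $m'\ge m$ at $s_0$. Let $E(s)$ be the
Eisenstein series attached to $\varphi$, and let $\varphi_R$ be the constant term
of $\varphi$ along $P(R)$.

By \cite[II.1.7]{MW2}, the cuspidal components of $E(s)$ are sums of Weyl
translates of the terms
\begin{equation}\label{3.2}
M_{Q|P(R)}(\sigma,\lambda_s)\varphi_R,\qquad Q\in\cP(M'),\quad Q\cap L=R.
\end{equation}
The term (\ref{3.2}) has exponent $\lambda_s$ with respect to $Q$. The operator
in it is a product of operators induced from $M_\gamma(\sigma,\lambda_s)$, one
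for each $\gamma\in\Sigma$ which is negative for $Q$.

If $\gamma_0$ is negative for $Q$, then all simple roots of $\ov P(R)$ are
positive for $Q$, so that $Q=\ov P(R)$. For every other $Q$ it follows from (G2)
that (\ref{3.2}) has a pole of order at most $m_1$ at $s_0$. For $Q=\ov P(R)$,
the term (\ref{3.2}) is the constant term of $M(\rho,s)\varphi$ along $R$. As
this constant term map is injective on $\rho$, the term has a pole of order
exactly $m'$.

An automorphic form is determined by its cuspidal components
\cite[I.3.7]{MW2}. Hence
$$E(s)=\sum_{j\ge-m'}E_j\,(s-s_0)^j,\qquad E_{-m'}\ne0,$$
and for $j<-m_1$ the only cuspidal exponent of $E_j$ is $\lambda_{s_0}$, taken
with respect to $\ov P(R)$. Now
$$-\Re\lambda_{s_0}=\mu+(\Re s_0)(-\varpi).$$
The vector $-\varpi$ is dominant for $\ov P(R)$. It is therefore a nonnegative
combination of the simple roots of $\ov P(R)$, and the coefficient of
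$-\gamma_0$ is positive. The vector $\mu$ has positive coefficients at all the
other simple roots. By Langlands' criterion \cite[I.4.11]{MW2}, $E_j$ is square
integrable for all $j<-m_1$.

The Casimir operator $\Omega$ acts on $E(s)$ by $\omega(s)=a+a's^2$. Here $a'>0$,
and $a$ is real because $\rho$ is unitary and trivial on $A_L(\R)^0$. Thus
$E_{-m'}$ is a square integrable eigenfunction with eigenvalue $\omega(s_0)$.
This eigenvalue must be real, and since $\Re s_0>0$, so is $s_0$. The form
$E_{-m'}$ has the other properties stated in 2).

Finally, suppose that $m'\ge m_1+2$. Then $E_{-m'+1}$ is square integrable too,
and
$$(\Omega-\omega(s_0))E_{-m'+1}=2a's_0E_{-m'}.$$
Taking the inner product with $E_{-m'}$ gives $E_{-m'}=0$, a contradiction. This
proves 1).
\end{proof}

\section{Cusp forms on classical groups}

In this section we prove part 1) of Theorem \ref{th0.1} for cuspidal $\pi$. By
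Lemma \ref{l1.1} and (\ref{1.2}) we may assume that $G=\wt G$.

\subsection{}
By the classification \cite{Ti}, we are in one of the following two cases over a
number field $F$.

{\bf A.} $G=\SL(V)$, where $V$ is a vector space over a central division algebra,
and $M$ is the stabilizer of a decomposition $V=W\oplus V_0$. Put
$V_n=W^n\oplus V_0$ and $G_n=\GL(V_n)$.

{\bf B.} $G$ is the simply connected cover of the derived group of the isometry
group of a nondegenerate $\pm$-hermitian space $V$ over a division algebra with
involution. The group $M$ is the stabilizer of a decomposition
$V=W\oplus V_0\oplus W^*$, with $W$ and $W^*$ totally isotropic and in duality.
Put $V_n=W^n\oplus V_0\oplus(W^*)^n$. If the isometry group is of unitary or
symplectic type, let $G_n$ be the isometry group of $V_n$. If it is of orthogonal
type, let
$$G_n=\GSpin(V_n)=(\Spin(V_n)\times\Gm)/\mu_2.$$

In all cases $G$ is the derived group of $G_1$, and $G_n$ has Levi subgroups
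$$M'=\GL(W)^n\times H\ \subset\ L=\GL(W^n)\times H,$$
where $H$ does not depend on $n$ and $L$ is maximal. For $\GSpin$ this uses the
fact that every central extension of $\GL(W^n)$ by $\Gm$ splits. Indeed, the
derived group is simply connected and the quotient by it is a split torus. We fix
such a splitting and restrict it to the blocks.

By part 2) of Lemma \ref{l1.1} we may replace $G$ by $G_1$. Then
$\pi=\tau\otimes\pi_0$, with cuspidal representations $\tau$ of $\GL(W)$ and
$\pi_0$ of $H$. Let $|\cdot|$ be the absolute value of the reduced norm. We
normalize $z$ so that $f(z)=r^S(\pi,z)$ belongs to $\tau|\cdot|^z\otimes\pi_0$.
In case A, characters are taken modulo characters of $G_n$.

\subsection{}
We recall the description of the discrete spectrum of inner forms of general
linear groups \cite{MW1}, \cite[\S5]{Ba}, \cite[\S18]{BR}. There is an integer
$b\geq1$, depending on $\tau$ and bounded in terms of $W$, with the following
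properties. A cuspidal datum $\bigotimes_i\tau_i|\cdot|^{s_i}$ with $\tau_1=\tau$
supports discrete spectrum only if all $\tau_i$ equal $\tau$ and the $s_i$ form,
in some order, an arithmetic progression with difference $b$. Conversely, let
$$\mu=\tfrac b2\,(n-1,\,n-3,\,\dots,\,1-n).$$
The iterated residues at $\mu$ of the Eisenstein series attached to
$\tau^{\otimes n}$ span a discrete representation $\Speh(\tau,n)$. It is
unramified outside $S$. Only the longest Weyl element contributes to the residue,
so its only cuspidal exponent is $-\mu$.

We apply \S3 to $G'=G_n$, $n\ge2$, with
$$\sigma=\tau^{\otimes n}\otimes\pi_0,\qquad\rho=\Speh(\tau,n)\otimes\pi_0,$$
and with $R$ the block upper triangular subgroup. Put $z=s-(n-1)b/2$. Then
$$\lambda_s=(z,\ z+b,\ \dots,\ z+(n-1)b).$$
Number the coordinates $e_0,\dots,e_{n-1}$. The set $\Sigma$ contains one root for
each $j$, whose rank one factor is $f(z+jb)$. The root with $j=0$ is $\gamma_0$.

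In case B, the set $\Sigma$ also contains the roots $e_i+e_j$, $i<j$. The
corresponding rank one group is of inner type $A$, with datum $\tau\otimes\tau'$.
Here $\tau'$ is obtained from $\tau$ by duality, by the involution and by a twist
with the central character of $\pi_0$. In particular
$\log\qf(\tau\otimes\tau')\ll\log\qf$. Let $h(x)$ be the partial factor of this
datum. By the description above, the intertwining operator of $\tau\otimes\tau'$
has no pole with $\Re x>0$ except possibly $x=b$. Proposition \ref{p2.2}
therefore gives
\begin{equation}\label{4.1}
n(h;[\tfrac14,\infty),T)\ll\ell(T).
\end{equation}
In case A put $h=1$. In both cases (\ref{3.1}) becomes
\begin{equation}\label{4.2}
r^S(\rho,s)=f(z)B(z),\qquad
B(z)=\prod_{j=1}^{n-1}f(z+jb)\prod_{0\le i<j<n}h(2z+(i+j)b).
\end{equation}
If $\Re z\ge-\frac14$, then $\Re s>0$, and every argument occurring in $B$ has
real part at least $\frac12$. So Proposition \ref{p3.1} applies in this
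half-plane. There we have $m_1=0$ unless
\begin{equation}\label{4.3}
z=0\qquad\text{or}\qquad z+jb\in\cR(\pi)\ \text{ for some }1\le j<n.
\end{equation}

\subsection{}
It remains to control the real poles. For this we use the classification of the
spherical unitary duals of $\GL_d$ and of the split symplectic and orthogonal
groups over a $p$-adic field \cite{Ta}, \cite{BM}, \cite{MT}. Consider the Satake
parameter in the standard representation of the dual group, and write the
absolute values of its eigenvalues as powers of the residue field cardinality. We
call the resulting real numbers the exponents. The classification implies:

(U) {\it The multiset of exponents of a unitary spherical representation is a
disjoint union of strings $\{a+\frac{l-1}2,\,a+\frac{l-3}2,\dots,a-\frac{l-1}2\}$
with $|a|<1$.}

In particular, if $\nu$ is an exponent, then the last member $\nu'$ of its string
satisfies
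\begin{equation}\label{4.4}
\nu'\equiv\nu\pmod\Z,\qquad\nu'<2-\nu.
\end{equation}
This also applies to $\GSpin$, since a spherical unitary representation of
$\GSpin$ factors through $\SO$ after an unramified unitary twist.

\begin{lem}\label{l4.1}
There is $n\ge2$, depending only on $G$, with the following property. For every
$\pi$ there is a set $\cZ\subset\R$ with $\#\cZ\ll1$ which contains all poles of
$fB$ in $\Re z\ge-\frac14$ that do not satisfy (\ref{4.3}).
\end{lem}

\begin{proof}
Let $z$ be such a pole. By Proposition \ref{p3.1} it is real, and there is a
square integrable automorphic form with cuspidal support $(\sigma,\lambda_s)$.
Also $z\le c_0$, if $c_0$ is chosen to serve for both $f$ and $h$.

In case A, the numbers $0,z,z+b,\dots,z+(n-1)b$ must form an arithmetic
progression with difference $b$. This forces $z=b$.

In case B, fix a finite place $v$ of $F$, not above $S$, at which $G_1$ and $G_n$
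are split. The spherical representation of $G_n(F_v)$ attached to
$(\sigma_v,\lambda_s)$ is unitary. Its exponents are the numbers
$$z+jb+x_i,\qquad-(z+jb)+x_i'\qquad(0\le j<n,\ 1\le i\le d),$$
together with the exponents of $\pi_{0,v}$. Here $d$ depends only on $W$, and the
$x_i$ and $x_i'$ depend only on $\tau_v$. Since $\tau_v$ and $\pi_{0,v}$ are
unitary, the $x_i$, the $x_i'$ and the exponents of $\pi_{0,v}$ are bounded in
absolute value by a constant $C_0$ which depends only on $G$.

Choose $n\ge2C_0+4$ and put $\nu=z+(n-1)b+x_1$. Then $\nu\ge n-\frac54-C_0$, so
the exponent $\nu'$ in (\ref{4.4}) is less than $-C_0-\frac34$. It can therefore
be neither of the form $z+jb+x_i$ nor an exponent of $\pi_{0,v}$. Thus
$\nu'=-(z+jb)+x_i'$ for some $i$ and $j$. Since $b$ is an integer, we obtain
$$2z\in x_i'-x_1+\Z.$$
This leaves $O(1)$ values of $z$ in $[-\frac14,c_0]$.
\end{proof}

From now on $n$ is fixed as in the lemma.

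\begin{lem}\label{l4.2}
We have $\#\cR(\pi)\ll\log\qf$.
\end{lem}

\begin{proof}
By (L2), all but $O(\#S)=O(\log\qf)$ elements of $\cR(\pi)$ are poles of $f$. Let
$x\ge0$, and let $y>x$ be a pole of $f$. If $B(y)\ne0$ and $y$ does not satisfy
(\ref{4.3}), then $y\in\cZ$. Otherwise one of two things happens. Either
$2y+(i+j)b$ is a zero of $h$ for some $i<j$, or for some $j\ge1$ the number
$y+jb$, which exceeds $x+1$, is a zero of $f$ or an element of $\cR(\pi)$. Using
(\ref{4.1}) and Proposition \ref{p2.2}, we get
$$k(x)\ll\log\qf+k(x+1)+n(f;[x+1,\infty),0)\ll\log\qf+k(x+\tfrac12).$$
Since $k(c_0)=0$, a bounded number of steps gives $k(0)\ll\log\qf$.
\end{proof}

\begin{prop}\label{p4.3}
Let $G$ be any group for which $\wt G$ is classical, and let $\pi$ be cuspidal.
Then $n(r(\pi,\cdot);\R,T)\ll\log(\wt\qf(\pi)+|T|)$.
\end{prop}

\begin{proof}
After the reductions made above, Proposition \ref{p2.2} and Lemma \ref{l4.2} give
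\begin{equation}\label{4.5}
n(f;[\tfrac14,\infty),T)\ll\ell(T).
\end{equation}
Together with (\ref{4.1}) this shows that
$$n(B;[-\tfrac14,\infty),T)\ll\ell(T).$$
By Lemmas \ref{l4.1} and \ref{l4.2}, the product $fB$ has $O(\log\qf)$ distinct
poles in $\Re z\ge-\frac14$. By part 1) of Proposition \ref{p3.1}, their orders
are bounded. Every pole of $f$ comes from a pole of $fB$ or a zero of $B$. Hence
$f$ has $O(\ell(T))$ poles, with multiplicity, in the region $\Re z\ge-\frac14$,
$|\Im z-T|\le1$.

We pass to $r$ by means of (\ref{1.2}), recalling that all zeros and poles of $r$
lie in $|\Re z|<c_0$. In the strip $|\Im z-T|\le1$, the function $r$ has
$O(\ell(T))$ zeros with $\Re z\ge\frac14$ and $O(\ell(T))$ poles with
$\Re z\ge-\frac14$. By (\ref{1.3}), the map $z\mapsto-\ov z$ interchanges zeros
and poles. So the second bound counts the zeros with $\Re z\le\frac14$. Thus we
have counted all zeros in the strip, and hence all poles.
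\end{proof}

\section{Logarithmic derivatives}

In this section we complete the proof of Theorem \ref{th0.1}. We first note that
its last two assertions follow from the first.

\begin{lem}\label{l5.1}
Let $G$ be arbitrary and $\pi$ discrete. Suppose that $A\ge1$, $q\ge2$ and
$$n(r(\pi,\cdot);\R,T)\le A\log(q+|T|)\qquad\text{for all }T\in\R.$$
Then $r(\pi,z)$ has order at most one, and
$$\int_T^{T+1}\left|\frac{r'(\pi,it)}{r(\pi,it)}\right|dt\ll A\log(q+|T|).$$
\end{lem}

\begin{proof}
By (\ref{1.3}), $r$ has no zeros or poles on $i\R$. Let $\eta$ run over the zeros
and poles with $\Re\eta>0$, and let $m(\eta)\in\Z$ be the order of $r$ at $\eta$.
Then $\Re\eta<c_0$, and $r$ has order $-m(\eta)$ at $-\ov\eta$. By hypothesis, the
canonical products $\Pi_+$ and $\Pi_-$ of genus one, formed with the zeros and
with the poles of $r$, converge and have order at most one. Since $r$ has finite
order, $r=e^{w}\,\Pi_+/\Pi_-$ with a polynomial $w$. The series
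$\sum m(\eta)\Re\eta/|\eta|^2$ converges absolutely, so
\begin{equation}\label{5.1}
\frac{r'(z)}{r(z)}=w_1(z)+\sum_\eta m(\eta)\frac{2\Re\eta}{(z-\eta)(z+\ov\eta)},
\end{equation}
where $w_1$ differs from $w'$ by a constant.

Let $z\to+\infty$ along the real axis. The sum tends to $0$, and the left hand
side is $O(1)$ by (G1). Hence $w_1$ is a constant of size $O(1)$. In particular
$w$ is linear, and $r$ has order at most one. Finally,
$$\int_T^{T+1}\frac{2\Re\eta}{|it-\eta|^2}\,dt\ll\frac1{1+|T-\Im\eta|^2}.$$
By (\ref{5.1}), the integral in the lemma is therefore
$$\ll1+A\sum_{j\in\Z}\frac{\log(q+|T|+|j|)}{1+j^2}\ll A\log(q+|T|).\qedhere$$
\end{proof}

\noindent
{\it Proof of Theorem \ref{th0.1}:}
By Lemma \ref{l5.1} it suffices to prove part 1). By Lemma \ref{l1.1} and
(\ref{1.2}) we may assume that $G=\wt G$.

Choose a nonzero form of level $N(\pi)$ in $\pi$. It has a nonzero cuspidal
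component along some parabolic subgroup of $M$, with Levi component $M_1$, say.
This gives a cuspidal representation $\sigma$ of $M_1(\A)$ and an exponent $\nu$
such that $\pi$ is a subquotient of the representation induced from
$(\sigma,\nu)$. By Langlands' construction of the discrete spectrum
\cite[Chapter 7]{L2}, \cite{MW2}, the exponent $\nu$ is real and bounded in terms
of $G$. The level of $\sigma$ is $O(N(\pi))$, and
$\|\chi_\sigma\|\ll1+\|\chi_\pi\|$. Comparing Gindikin--Karpelevich factors, we
get
$$r^S(\pi,z)=\prod_\gamma r^S_\gamma(\sigma,\nu+z\varpi).$$
Here $\varpi$ is the generator of $(\af_M^G)^*$ which defines the variable $z$,
and $\gamma$ runs over the reduced roots of $A_{M_1}$ in $U$. For each of them
$\varpi(\gamma^\vee)>0$.

The simple factors of the rank one Levi subgroups which occur here are classical.
By Proposition \ref{p4.3} and (\ref{1.2}), each factor of the product has
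$O(\ell(T))$ zeros and poles with $|\Re z|\le c_0$ and $|\Im z-T|\le1$. Applying
(\ref{1.2}) once more, we obtain the same bound for $r(\pi,z)$. By (G1) there are
no zeros or poles with $|\Re z|>c_0$.
\hfill$\Box$

\noindent
{\it Proof of Corollary \ref{c0.2}:}
Let $M$ be any Levi subgroup and $\alpha$ a reduced root of $A_M$. Apply Theorem
\ref{th0.1} to the rank one Levi subgroup attached to $\alpha$. Part 2) is the
estimate (TWN+) for the factor $r_\alpha$. Summation over $T\in\Z$ gives
$$\int_\R\left|\frac{r_\alpha'(\pi,it)}{r_\alpha(\pi,it)}\right|\frac{dt}{1+t^2}
\ll\log\wt\qf(\pi).$$
This implies (TWN), which asks only for a bound by a fixed power of the
archimedean parameter times an arbitrarily small power of the level.
\hfill$\Box$

\section{The examples of $E_6$ and $E_7$}

In this section we prove Theorem \ref{th0.3}. The cuspidal representation $\pi$
is fixed, and all constants may depend on it. By Lemma \ref{l1.1} we may assume
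that $G$ is simply connected of type $E_d$, $d=6$ or $7$. In Bourbaki's numbering
we may take $M$ to be obtained by removing $\alpha=\alpha_d$. Let $z$ be the
coefficient of the corresponding fundamental weight. Then
\begin{equation}\label{6.1}
f(z)=r^S(\pi,z)=\frac{L^S(z)}{L^S(z+1)},
\end{equation}
where $L^S$ is the partial $L$-function of degree $16$ or $27$ \cite{L1}.

Let $G'$ be the split simply connected group of type $E_{d+1}$, and put
$\beta=\alpha_{d+1}$. The root $\beta$ is orthogonal to all roots of $M$. Hence
$G'$ has Levi subgroups
$$M'=M\times\beta^\vee(\Gm)\ \subset\ L=M\ltimes\SL_2,$$
and $L$ is maximal. Let $\sigma$ and $\rho$ be the pull-backs of $\pi$ to $M'$
and $L$ under the projections onto $M$. Thus $\rho$ is trivial on $\SL_2$, and the
assumptions of \S3 hold with $\mu=\beta/2$.

Let $\varpi$ be the fundamental weight of $G'$ attached to $\alpha$, and put
$z=s-\frac12$. Then $\lambda_s(\beta^\vee)=-1$ and $\lambda_s(\alpha^\vee)=z+1$.
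The elements of $\Sigma$, and the values of $\lambda_s$ on the absolute coroots
lying over them, are as follows. The last two columns occur only for $d=7$.
$$\begin{array}{c|c|c|c|c}
\alpha+\beta&\alpha&2\alpha+\beta&3\alpha+\beta&3\alpha+2\beta\\ \hline
z&z+1&2z+1&3z+2&3z+1
\end{array}$$
We have $\gamma_0=\alpha+\beta=s_\beta\alpha$. Since $s_\beta$ fixes $\sigma$,
the factor attached to $\gamma_0$ is $f(z)$. Thus $r^S(\rho,s)=f(z)B(z)$, where
$B$ is the product of the factors attached to the remaining roots.

For $\Re z\ge-\frac14$ we have $\Re s>0$, and all entries of the table other than
the first have real part at least $\frac14$. Each of the finitely many rank one
operators involved has only finitely many poles in the right half-plane. So
Proposition \ref{p2.2} gives
$$n(f;[\tfrac14,\infty),T)+n(B;[-\tfrac14,\infty),T)\ll\log(2+|T|).$$
By Proposition \ref{p3.1}, all poles of $fB$ with $\Re z\ge-\frac14$ are real.
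They lie in a bounded interval, so there are finitely many of them. It follows
that $f$ has $O(\log(2+|T|))$ poles with $\Re z\ge-\frac14$ and $|\Im z-T|\le1$.
The last paragraph of the proof of Proposition \ref{p4.3} now gives part 1) of
the assertion, and Lemma \ref{l5.1} gives parts 2) and 3). This proves Theorem
\ref{th0.3}.

Finally, by (\ref{6.1}) we have
$$L^S(z)=L^S(z+k)\prod_{j=0}^{k-1}f(z+j).$$
Given a vertical strip, choose $k$ so large that $L^S(z+k)$ is an absolutely
convergent Euler product there. Together with (\ref{1.2}), this gives the bound
for the zeros and poles of $L^S$ stated in the introduction.

\end{document}
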